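\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tOh}{\widetilde{O}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}

\newcommand{\defproblem}[3]{%
\begin{center}\fbox{\begin{minipage}{.95\linewidth}
\textsc{#1}\par\smallskip
\emph{Input:} #2\par\smallskip
\emph{Task:} #3
\end{minipage}}\end{center}}

\title{Simulating Automata in Matrix Multiplication Time:\\
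NFAs with Few Runs and Hidden Markov Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Running a dense $n$-state automaton on a string of length $\ell$ takes $\ell$
matrix-vector products, each depending on the previous one. The NFA Acceptance
hypothesis of Bringmann, Gr{\o}nlund, K\"unnemann and Larsen expresses the
belief that fast matrix multiplication cannot speed up such a computation.

We show that, for nonnegative matrices whose partial products have bounded
numerical range, all $\ell$ dependent products together cost essentially the
same as \emph{one} product of an $n\times n$ and an $n\times\ell$ matrix. This
is $n^{\omega+o(1)}$ for $\ell=n$, and $n^{1+\delta}$ per letter when $\ell$ is
a sufficiently large polynomial in $n$. We obtain this running time for:
\begin{itemize}
\item NFA Acceptance, whenever at most $2^{n^{o(1)}}$ runs connect any two
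states on any substring of the input. This class contains the instances of the
known reductions from Orthogonal Vectors, Triangle Detection and $k$-Clique. On
it, our bounds match the lower bounds from Triangle Detection for $\ell=n$ and
from Orthogonal Vectors for long strings.
\item Likelihoods and posteriors in Hidden Markov Models with positive
transition probabilities, up to inverse polynomial relative error, for every
observation sequence. Thus the classical $O(n^2\ell)$ forward--backward
algorithm can be beaten by a polynomial factor.
\item Likelihoods and posteriors in \emph{every} Hidden Markov Model, with high
probability over observations generated by the model.
\end{itemize}
We do not decide the hypothesis for unrestricted NFAs. Our results show that
any dense instances witnessing it must have $2^{n^{\Omega(1)}}$ runs.
\end{abstract}

\section{Introduction}

The standard way to run a nondeterministic finite automaton (NFA) on a string is
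to update the set of reachable states letter by letter. The standard way to
compute the likelihood of a sequence of observations in a Hidden Markov Model
(HMM), the \emph{forward algorithm}~\cite{Rabiner89}, is the same procedure with
probabilities in place of bits. With $n$ states and $\ell$ letters, both take
time $O(n^2\ell)$. Both multiply the same matrix with $\ell$ vectors. If these
vectors were known in advance, one fast matrix multiplication would do all the
work, but each vector becomes available only after the previous product.

Bringmann, Gr{\o}nlund, K\"unnemann and Larsen~\cite{BGKL24} conjectured that
this dependency cannot be circumvented. Their \emph{NFA Acceptance hypothesis}
rules out time $O((n^2\ell)^{1-\eps})$ for dense NFAs. They also pointed out
that a claimed sequence of state sets can be \emph{verified} with one matrix
multiplication. So there is a polynomial gap between checking a simulation and
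finding it. In this paper we close this gap for a large class of automata.

Throughout, $\MM(n,\ell)\ge n^2+n\ell$ is the time to multiply an $n\times n$
and an $n\times \ell$ matrix of $O(\log(n\ell))$-bit integers on the word RAM,
and $\tOh$ hides factors polylogarithmic in $n\ell$. Up to such factors:
\begin{itemize}
\item $\MM(n,\ell)\le n^{2+o(1)}$ for $\ell\le n^{0.32}$~\cite{VXXZ24};
\item $\MM(n,n)\le n^{\omega+o(1)}$, where $\omega<2.372$~\cite{VXXZ24}, and
$\omega\le 9/4$ by a recent preprint~\cite{OpenAIomega};
\item for every $\delta>0$ there is a $C$ with
$\MM(n,\ell)=O(\ell n^{1+\delta})$ for $\ell\ge n^C$~\cite{LottiR83}.
\end{itemize}

\subsection{Results I: NFAs with Few Runs}

For an NFA $M$ without $\eps$-transitions and a string $x$, let $K(M,x)\ge 1$ be
the largest number of runs from a state $p$ to a state $q$ on a substring of
$x$, over all $p$, $q$ and substrings. This is a form of the degree of
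ambiguity. If every state of $M$ lies on some accepting run, then $K(M,x)$ is at
most the largest number of accepting runs on a string of length at most
$|x|+2n$.

\begin{theorem}\label{thm:nfa}
There is a Las Vegas algorithm that, given an $n$-state NFA $M$ over an alphabet
$\Sigma$ and a string $x$ of length $\ell$, computes the set of reachable states
after every prefix of $x$ in expected time
\[
\tOh\big(\log^3(2K)\cdot|\Sigma|^2\cdot \MM(n,\ell)\big),
\qquad\text{where } K=K(M,x).
\]
The algorithm is always correct and does not need to know $K$.
\end{theorem}

Let the alphabet have size $n^{o(1)}$. For $K\le 2^{n^{o(1)}}$, deciding
acceptance is then as fast as the nondeterministic verifier of~\cite{BGKL24}, up
to subpolynomial factors. In the central setting $\ell=n$ the running time is
$n^{\omega+o(1)}$. It remains truly subcubic as long as
$\log K\le n^{(3-\omega)/3-\Omega(1)}$.

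The reductions that support the hypothesis in~\cite{BGKL24} all produce
instances with polynomial~$K$. On such instances the theorem is tight in two
regimes (Section~\ref{sec:lower}). For $\ell=n$, any polynomial improvement
would beat the $n^{\omega}$ bound for Triangle Detection. For long strings, the
time $n^{1+\delta}$ per letter cannot be lowered to $n^{1-\delta}$ under the
Orthogonal Vectors hypothesis.

\subsection{Results II: Hidden Markov Models}

An HMM on the states $[n]$ has an initial distribution $\pi$, transition
probabilities $p(u,v)$, and emission probabilities $e(u,c)$. It generates a
hidden path $X_1,\dots,X_\ell$ and observations $o=(o_1,\dots,o_\ell)$, where
$o_t$ is drawn from $e(X_t,\cdot)$. We assume that all probabilities are integer
multiples of $1/Q$, and that the model is stored in memory. The emission
alphabet may be arbitrarily large.

\begin{theorem}\label{thm:hmm}
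Let $0<\eps<1$ and $b=\log(2Q/\eps)$. Each of the following can be done in time
$\tOh(b^3\cdot\MM(n,\ell))$, with high probability over the coins of the
algorithm.
\begin{enumerate}
\item[(a)] Suppose that $p(u,v)>0$ for all $u,v$. For every observation sequence
$o$, compute the likelihood $\Pr[o]$ within a factor $1\pm\eps$. If it is
nonzero, also compute all posteriors $\Pr[X_t=u\mid o]$ within a factor
$1\pm\eps$, and sample a hidden path from the posterior distribution up to total
variation distance $\eps$.
\item[(b)] Let the HMM be arbitrary. With probability at least $1-\eps$ over an
observation sequence $o$ generated by the HMM, compute $\Pr[o]$ within a factor
$1\pm\eps$, and compute the posterior distribution of each $X_t$ and sample a
hidden path, both up to total variation distance $\eps$.
\end{enumerate}
\end{theorem}

No mixing assumption is hidden here. Transition probabilities may be as small as
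$2^{-n^{o(1)}}$, emission probabilities may vanish, and the first observation
may determine the last hidden state almost completely. For $\ell=n$, part~(a) is
again optimal unless Triangle Detection can be improved. The same method
evaluates probabilistic automata and approximates the cost of a Viterbi path
when costs are bounded (Corollaries~\ref{cor:pfa} and~\ref{cor:viterbi}).

\subsection{Earlier Work}

\paragraph{NFAs.}
The best published bound we know for dense NFAs is
$n^2\ell/2^{\Omega(\sqrt{\log n})}$ for $\ell\ge n$. It follows from the online
matrix-vector algorithm of Larsen and Williams~\cite{LarsenW17},
see~\cite{BGKL24}. If $K$ is much smaller than $n$, the textbook algorithm is
already fast, because it follows at most $nK$ transitions per letter. This gives
nothing for $K\ge n$. Chistikov, Pi\'orkowski, Rino and van der
Merwe~\cite{CPRM26} observe that polynomially ambiguous NFAs suffice for the
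known reductions, and suggest that this class may already be hard.
Theorem~\ref{thm:nfa} shows that cubic hardness would require an ambiguity of
$2^{n^{\Omega(1)}}$ at the given input length.

\paragraph{HMMs.}
The forward algorithm can be accelerated by logarithmic factors using
repetitions in the observations~\cite{LMWZ09}. We know of no earlier polynomial
improvement for general dense models in either setting of
Theorem~\ref{thm:hmm}. The lower bound of Backurs and Tzamos~\cite{BackursT17}
concerns the exact most likely path, which is a different problem.

\paragraph{Sources of ideas.}
Correcting a cheap sequential simulation by accurate steps that are carried out
independently of each other is the idea of the parareal method~\cite{LMT01}.
Solving for the residual of a linear system by sampling goes back to
Halton~\cite{Halton62}. Lemma~\ref{lem:variance} is a version of the total
variance argument for Markov decision processes by Azar, Munos and
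Kappen~\cite{AMK13}, which Sidford, Wang, Wu, Yang and Ye~\cite{SWWYY18}
combined with variance reduction. Our sampler uses Seidel's technique for
finding witnesses~\cite{Seidel95}. What we add is a contraction bound with a
constant number of samples regardless of the length of the chain, and a doubling
scheme that reduces non-stochastic products to stochastic ones.

\subsection{Techniques}

Suppose first that all matrices are row-stochastic, so that every step takes
averages. Given guesses for all $\ell$ vectors, one matrix multiplication
reveals the local error of every guess. To correct the guesses, we propagate
these errors sequentially through a sparse random copy of the chain, in which
each state averages over five sampled predecessors. One would expect the
sampling noise to accumulate over the $\ell$ steps. It does not: in a suitable
norm, each such round halves the error (Section~\ref{sec:contraction}). The
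samples are themselves obtained by matrix multiplication
(Section~\ref{sec:batch}).

General products are not stochastic, and their values can be exponentially large
or small. However, once we know the vectors of a simulation started from the
all-ones vector, the \emph{ratio} between any other simulation and this one
evolves by averaging. We therefore cut the string into windows and simulate each
from the all-ones vector. To merge two adjacent windows, we only have to change
the starting vector of the second one, and this is a stochastic problem. After
$\log\ell$ levels of merging we are done (Section~\ref{sec:doubling}).

\section{Weighted Colored Walk Framework}\label{sec:framework}

All our results follow from one algorithm for a weighted version of the
node-colored walk problem of~\cite{BGKL24}. We write $\circ$ for the entrywise
product of vectors and $\one$ for the all-ones vector.

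\defproblem{Weighted Colored Walk}{A matrix $A\in\N^{n\times n}$ and weight
vectors $d_1,\dots,d_\ell\in\N^n$.}{Approximate the vectors $x_0=\one$ and
$x_t=A(d_t\circ x_{t-1})$ for $1\le t\le\ell$.}

Let $D_t$ be the diagonal matrix with diagonal $d_t$. For $0\le s\le t\le\ell$
define the \emph{transfer matrix}
\[
T_{s,t}=(AD_t)(AD_{t-1})\cdots(AD_{s+1}),
\]
so that $T_{s,s}=I$ and $x_t=T_{0,t}\one$.

\begin{definition}
An instance has \emph{spread at most $K$} if, for all $s<t$, any two nonzero
entries of $T_{s,t}$ differ by a factor of at most $K$. A vector $\hat x$ is an
\emph{$\eta$-approximation} of a nonnegative vector $x$ if
$e^{-\eta}x(v)\le\hat x(v)\le e^{\eta}x(v)$ for all $v$.
\end{definition}

The spread does not restrict the pattern of zeros or the common scale of the
entries. An $\eta$-approximation has exactly the same support as the vector it
approximates. We store such a vector as a power of two times an integer vector.
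``With high probability'' means with probability at least $1-(2n\ell)^{-c}$ for
any desired constant $c$.

\begin{theorem}[Main theorem]\label{thm:main}
Given $b\ge1$ and an instance of Weighted Colored Walk with entries and spread
at most $2^b$, we can compute $2^{-b}$-approximations of $x_1,\dots,x_\ell$ with
high probability in time $\tOh(b^3\cdot\MM(n,\ell))$.
\end{theorem}

If $b>n$, the direct algorithm in floating point arithmetic takes time
$\tOh(b^2n^2\ell)$, which is within this bound. So we assume $b\le n$ from now
on. The proof occupies the next three sections.

\section{Correcting Errors with Five Samples}\label{sec:contraction}

A \emph{chain} of length $L$ consists of finite sets $S_0,\dots,S_L$ and
row-stochastic matrices $P_1,\dots,P_L$, where $P_t$ has rows indexed by $S_t$
and columns indexed by $S_{t-1}$. Given $f_0\in[0,1]^{S_0}$, we want to compute
the vectors $f_t=P_tf_{t-1}$. For a sequence $g=(g_0,\dots,g_L)$ with
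$g_t\in\mathbb{R}^{S_t}$, its \emph{residual} is
\[
\res(g)_t=P_tg_{t-1}-g_t\qquad(1\le t\le L).
\]

For the analysis, fix $\tau\in[L]$ and $v\in S_\tau$. Consider the random walk
that starts at $V_\tau=v$ and moves backwards, drawing $V_{t-1}$ from
$P_t(V_t,\cdot)$. For a sequence $\rho=(\rho_1,\dots,\rho_L)$ let
\[
\|\rho\|^2=\E_V\Big[\Big(\sum_{t=1}^{\tau}\rho_t(V_t)\Big)^2\Big].
\]
This is a seminorm induced by a bilinear form, and it is at most $L$ times the
largest absolute value of an entry of $\rho$. Our algorithm will not depend on
$\tau$ and $v$.

\begin{lemma}\label{lem:error}
If $g_0=f_0$, then $|f_\tau(v)-g_\tau(v)|\le\|\res(g)\|$.
\end{lemma}
\begin{proof}
We have $\E_V[\res(g)_t(V_t)]=\E_V[g_{t-1}(V_{t-1})]-\E_V[g_t(V_t)]$. Summing
over $t\le\tau$ gives $\E_V[f_0(V_0)]-g_\tau(v)=f_\tau(v)-g_\tau(v)$. Now apply
the Cauchy--Schwarz inequality.
\end{proof}

For a sequence $h=(h_0,\dots,h_L)$ and $u\in S_t$, let $\Var_t(h;u)$ be the
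variance of $h_{t-1}(U)$ when $U$ is drawn from $P_t(u,\cdot)$. The \emph{total
variance} of $h$ is
\[
\mathcal{V}(h)=\E_V\Big[\sum_{t=1}^{\tau}\Var_t(h;V_t)\Big].
\]

\begin{lemma}\label{lem:variance}
If $h_0=0$, then $\mathcal{V}(h)\le\|\res(h)\|^2$.
\end{lemma}
\begin{proof}
Let $\Delta_t=h_{t-1}(V_{t-1})-(P_th_{t-1})(V_t)$. Since $h_0=0$,
\[
-\sum_{t=1}^\tau\res(h)_t(V_t)=h_\tau(v)+\sum_{t=1}^\tau\Delta_t .
\]
Conditioned on $V_\tau,\dots,V_t$, the terms $\Delta_{t'}$ with $t'>t$ are
fixed, and $\Delta_t$ has mean zero and variance $\Var_t(h;V_t)$. Hence all
mixed terms vanish when we square and take expectations, and
$\|\res(h)\|^2=h_\tau(v)^2+\mathcal{V}(h)$.
\end{proof}

A \emph{sample of $P_t$} is a random map $U\colon S_t\to S_{t-1}$ such that
$U(u)$ has distribution $P_t(u,\cdot)$ for each $u$. The values $U(u)$ for
different $u$ may be arbitrarily correlated. This freedom is what will let us
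generate samples by matrix multiplication.

Let $U_{t,1},\dots,U_{t,5}$ be samples of $P_t$, where all $5L$ maps are
independent. They define sparse row-stochastic matrices $\hat P_t$ by
\[
(\hat P_t y)(u)=\frac15\sum_{i=1}^5 y(U_{t,i}(u)).
\]

\begin{lemma}[Contraction]\label{lem:contraction}
Let $\rho$ be fixed. Define $h_0=0$ and $h_t=\rho_t+\hat P_th_{t-1}$, and let
$\rho'=\rho+\res(h)$. Then $\E\|\rho'\|^2\le\frac14\|\rho\|^2$, where the
expectation is over the samples.
\end{lemma}
\begin{proof}
By definition, $\rho'_t=(P_t-\hat P_t)h_{t-1}$. Condition on the samples of
$P_1,\dots,P_{t-1}$. This fixes $h_{t-1}$ and $\rho'_1,\dots,\rho'_{t-1}$. For
each $u\in S_t$, the value $\rho'_t(u)$ then has mean zero and variance
$\Var_t(h;u)/5$. In particular, $\E\rho'=0$.

The walk $V$ is independent of the samples. Once we fix it, the terms
$\rho'_t(V_t)$ are martingale differences in increasing order of $t$. Each
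involves only one entry of $\rho'_t$, so correlations within a sample play no
role. Averaging over $V$ gives
\[
\E\|\rho'\|^2=\tfrac15\,\E\,\mathcal{V}(h).
\]
On the other hand, Lemma~\ref{lem:variance} and $\E\rho'=0$ give
\[
\E\,\mathcal{V}(h)\le\E\|\rho'-\rho\|^2=\E\|\rho'\|^2+\|\rho\|^2 .
\]
All these expectations are finite, so $4\,\E\|\rho'\|^2\le\|\rho\|^2$.
\end{proof}

If $\rho=\res(g)$, then $\rho'=\res(g+h)$. Thus one sparse sequential pass
halves the root mean square of the residual norm, regardless of $L$.

\section{Stochastic Chains in Matrix Multiplication Time}\label{sec:batch}

Let $A$ be the input matrix, and let $B$ be a precision parameter with
$b+\log(2n\ell)\le B\le\tOh(b)$. A chain with $S_0=[n]$ is \emph{represented} by
vectors $w_1,\dots,w_L\in\N^n$ with $O(B)$-bit entries if
$\supp(w_t)\subseteq S_{t-1}$, $S_t=\supp(Aw_t)$, and
\[
P_t(v,u)=\frac{A(v,u)\,w_t(u)}{(Aw_t)(v)} .
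\]
In this section we are given a collection of represented chains of total length
at most $\ell$. We process all of them together, with one matrix column for each
of their steps. To keep the notation simple, $t$ ranges over the steps of all
chains.

\begin{lemma}[Products]\label{lem:products}
Given vectors $g_{t-1}$ with $\tOh(B)$-bit fixed point entries, we can compute
all $P_tg_{t-1}$ with additive error $2^{-\Theta(B)}$ in time
$\tOh(B^2\cdot\MM(n,\ell))$, for any desired constant in the exponent.
\end{lemma}
\begin{proof}
Extend $g_{t-1}$ by zeros outside $S_{t-1}$. Compute all vectors
$A(w_t\circ g_{t-1})$ and $Aw_t$ exactly. After splitting the numbers into
machine words, this takes $\tOh(B^2)$ products of an $n\times n$ and an
$n\times\ell$ matrix. Then divide entrywise.
\end{proof}

\begin{lemma}[Samples]\label{lem:samples}
After preprocessing in time $\tOh(B^3\cdot\MM(n,\ell))$, there is a procedure
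that produces one sample of every $P_t$, independently for different $t$ and
different calls. With high probability a call finishes in time
$\tOh(B^2\cdot\MM(n,\ell))$.
\end{lemma}
\begin{proof}
Write $A=\sum_i2^iA^{(i)}$ and $w_t=\sum_j2^jw_t^{(j)}$ with $0/1$ matrices and
vectors. There are $O(B^2)$ pairs $(i,j)$. Let
\[
\Gamma_{t,v}^{i,j}=\{u: A^{(i)}(v,u)=w_t^{(j)}(u)=1\}.
\]
We compute the sizes of all these sets by $O(B^2)$ matrix products. For each
$(t,v)$ we store the prefix sums of the numbers
$2^{i+j}|\Gamma^{i,j}_{t,v}|$, whose total is $(Aw_t)(v)$. This is the
preprocessing.

To sample a predecessor of $v\in S_t$, first choose $(i,j)$ with probability
proportional to $2^{i+j}|\Gamma_{t,v}^{i,j}|$. We do this by drawing a uniform
integer below $(Aw_t)(v)$, using rejection sampling, and searching for it among
the prefix sums. Then choose a uniform element of $\Gamma_{t,v}^{i,j}$. A state
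$u$ is chosen with probability
\[
\sum_{(i,j):\,u\in\Gamma_{t,v}^{i,j}}\frac{2^{i+j}}{(Aw_t)(v)}=P_t(v,u).
\]

It remains to find the uniform elements. In one \emph{trial}, we draw for every
$t$ and every $r\in\{1,\dots,\lceil\log n\rceil+1\}$ a set
$Z_{t,r}\subseteq[n]$ that contains each element independently with probability
$2^{-r}$. For all $t,v,i,j,r$ we compute the size and the sum of the elements of
$\Gamma_{t,v}^{i,j}\cap Z_{t,r}$. This takes $\tOh(B^2)$ matrix products.

Let $\Gamma$ be the set chosen for $(t,v)$, and let
$r=\lceil\log|\Gamma|\rceil+1$. Then $\frac14\le|\Gamma|2^{-r}\le\frac12$, so
$\Gamma\cap Z_{t,r}$ is a singleton with probability
\[
|\Gamma|\,2^{-r}(1-2^{-r})^{|\Gamma|-1}\ge\tfrac14\cdot\tfrac12 .
\]
In that case the sum identifies its element, which is uniform in $\Gamma$ by
symmetry. We repeat the trials until every pair $(t,v)$ has succeeded, and each
pair uses its first success. With high probability $O(\log(2n\ell))$ trials
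suffice. The output for step $t$ depends only on random bits reserved for $t$,
which gives the independence.
\end{proof}

We analyze all algorithms with this exact sampler and abort if the time bound is
exceeded. As we make only polynomially many calls, this happens with inverse
polynomial probability.

\begin{lemma}[Averaging]\label{lem:averaging}
Let each chain come with a vector $f_0\in[0,1]^n$ of $O(B)$-bit fixed point
numbers, and let $\zeta=2^{-\Theta(B)}$. With high probability we can compute
all vectors $f_t$ of all chains with additive error at most $\zeta$ in time
$\tOh(B^3\cdot\MM(n,\ell))$.
\end{lemma}
\begin{proof}
We describe the algorithm for one chain of length $L$. All chains perform their
rounds simultaneously. We compute with multiples of a sufficiently small power
of two $\delta=2^{-\Theta(B)}$. Start with $g_0=f_0$ and $g_t=0$ for $t\ge1$. A
\emph{round} has three steps.
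\begin{enumerate}
\item By Lemma~\ref{lem:products}, compute $\tilde\rho$ within $\delta$ of
$\rho=\res(g)$ in every entry.
\item By five fresh calls to Lemma~\ref{lem:samples}, obtain
$\hat P_1,\dots,\hat P_L$.
\item Set $\tilde h_0=0$. For $t=1,\dots,L$ let $\tilde h_t$ be
$\tilde\rho_t+\hat P_t\tilde h_{t-1}$, rounded to multiples of $\delta$. Replace
$g$ by $g+\tilde h$.
\end{enumerate}

\paragraph{Correctness.}
Fix $\tau$ and $v$. Let $h$ be the sequence that Step~3 would produce without
rounding. Since $\hat P_t$ is row-stochastic, $\tilde h$ and $h$ differ by at
most $L\delta$ in every entry. The new residual is
\[
\res(g+\tilde h)=\big(\tilde\rho+\res(h)\big)+(\rho-\tilde\rho)
+\res(\tilde h-h).
\]
Lemma~\ref{lem:contraction} applies to the first term, conditioned on the
earlier rounds. The other two terms together are at most $3L\delta$ in every
entry, and $\|\tilde\rho\|\le\|\rho\|+L\delta$. Let $a_i$ be the square root of
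$\E\|\res(g)\|^2$ after $i$ rounds. The triangle inequality gives
\[
a_{i+1}\le\tfrac12(a_i+L\delta)+3L^2\delta\le\tfrac12a_i+4L^2\delta .
\]
Initially only $\res(g)_1=P_1f_0$ can be nonzero, so $a_0\le1$. Hence
$a_i\le2^{-i}+8L^2\delta$.

By Lemma~\ref{lem:error} and Markov's inequality, $|f_\tau(v)-g_\tau(v)|>\zeta$
has probability at most $a_i^2/\zeta^2$. After $O(B)$ rounds this is small
enough for a union bound over all, at most $n\ell$, choices of chain, $\tau$
and~$v$.

\paragraph{Running Time.}
One round multiplies $1+\max_{t,u}|g_t(u)|$ by at most $O(L)$, so all numbers
have $\tOh(B)$ bits. Steps~1 and~2 take time $\tOh(B^2\cdot\MM(n,\ell))$. Step~3
is the only sequential part. It performs $O(n\ell)$ arithmetic operations over
all chains. There are $O(B)$ rounds, and the preprocessing of
Lemma~\ref{lem:samples} is done once.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:doubling}

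Let $K=2^b$ and $J=\lceil\log\ell\rceil$, and set
\[
B=b+\lceil\log n\rceil+(J+2)\lceil\log(4\ell)\rceil,
\qquad \eta_j=(4\ell)^j\,2^{-B}.
\]
For $j\le J$ we have $\eta_j\le2^{-b}/(4\ell)^2$.

The \emph{windows of level $j$} are the intervals $(s,\min\{s+2^j,\ell\}]$,
where $s<\ell$ is a multiple of~$2^j$. For $j=0,\dots,J$ we establish the
following invariant.

\begin{quote}
For each window of level $j$ with left endpoint $s$, and each $t$ in this
window, we know an $\eta_j$-approximation of $T_{s,t}\one$. It is stored as a
power of two times a vector of $O(B)$-bit integers.
\end{quote}

At level $0$ the required vectors are $Ad_t$, which we compute exactly. At level
$J$ the only window is $(0,\ell]$, so the invariant gives the theorem.

We will use that the nonzero entries of $T_{s,t}\one$ differ by a factor of at
most $nK$. Indeed, each is a sum of between $1$ and $n$ nonzero entries of
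$T_{s,t}$. In particular, $O(B)$ bits per entry suffice to store such a vector
with relative error $2^{-B}/4$.

\paragraph{Merging Two Windows.}
Assume the invariant for level $j<J$, and write $\eta=\eta_j$. A window of level
$j+1$ either is already a window of level $j$, or consists of two such windows
$(s,m]$ and $(m,m+L]$. In the second case the vectors of the left half stay
unchanged. For the right half let
\[
z=T_{s,m}\one,\qquad y_t=T_{m,t}\one,\qquad
y'_t=T_{s,t}\one=T_{m,t}\,z\qquad(m\le t\le m+L).
\]
We know $\eta$-approximations $\hat z$ of $z$ and $\hat y_t$ of $y_t$, where we
put $\hat y_m=\one$. We must approximate $y_t'$. If $z=0$, then all $y'_t$
vanish, so assume $z\ne0$.

Let $w_t$ be $d_t\circ\hat y_{t-1}$, scaled by a power of two to a vector of
$O(B)$-bit integers. These vectors represent a chain $P_{m+1},\dots,P_{m+L}$
with $S_t=\supp(y_t)$. Let $Z$ be the power of two with
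$Z/2<\max_u\hat z(u)\le Z$. Define $f_m=\hat z/Z$ and $f_t=P_tf_{t-1}$, extended
by zeros outside $S_t$.

\begin{lemma}\label{lem:ratio}
For $m\le t\le m+L$, the vector $Z\,(\hat y_t\circ f_t)$ is a
$(2(t-m)+1)\eta$-approximation of $y'_t$.
\end{lemma}
\begin{proof}
For $t=m$ this vector is $\hat z$. Let $t>m$. If $v\notin S_t$, then row $v$ of
$T_{m,t}$ is zero, and both vectors vanish at $v$. For $v\in S_t$, the
definition of $P_t$ gives
\[
\hat y_t(v)f_t(v)=\frac{\hat y_t(v)}{(AD_t\,\hat y_{t-1})(v)}\cdot
\big(AD_t(\hat y_{t-1}\circ f_{t-1})\big)(v).
\]
The numerator and the denominator of the fraction are both within a factor
$e^{\pm\eta}$ of $y_t(v)$. The matrix $AD_t$ is nonnegative and maps $y'_{t-1}$
to $y'_t$. The claim follows by induction.
\end{proof}

Lemma~\ref{lem:averaging} computes $f_t$ with small \emph{additive} error. The
bound on the spread turns this into a small relative error.

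\begin{lemma}\label{lem:gap}
For $m<t\le m+L$, every nonzero entry of $f_t$ is at least
$\theta=1/(4n^2K^2)$.
\end{lemma}
\begin{proof}
Let $f_t(v)>0$. Then $y'_t(v)>0$ by Lemma~\ref{lem:ratio}, so there is a $u$
with $T_{m,t}(v,u)>0$ and $z(u)>0$. By the bound on the spread,
$T_{m,t}(v,u)\ge y_t(v)/(nK)$ and $z(u)\ge z_{\max}/(nK)$, where $z_{\max}$ is
the largest entry of $z$. Therefore $y'_t(v)\ge y_t(v)\,z_{\max}/(nK)^2$.

Moreover, $Z\le2e^{\eta}z_{\max}$ and $\hat y_t(v)\le e^\eta y_t(v)$.
Lemma~\ref{lem:ratio} now gives
\[
f_t(v)\ge\frac{e^{-(2L+1)\eta}\,y'_t(v)}{Z\,\hat y_t(v)}
\ge\frac{e^{-(2L+3)\eta}}{2n^2K^2}\ge\theta ,
\]
since $(2L+3)\eta\le5\ell/(4\ell)^2<\ln2$.
\end{proof}

\paragraph{Completing the Step.}
The chains of all merges on this level have total length at most $\ell$. We
apply Lemma~\ref{lem:averaging} to all of them at once with
$\zeta=\theta\,2^{-B}/4$, and obtain vectors $g_t$. We then replace every entry
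below $\theta/2$ by zero. By Lemma~\ref{lem:gap}, the resulting $g_t$ has the
same support as $f_t$ and relative error at most $2^{-B}/4$.

Our approximation of $y'_t$ is $Z(\hat y_t\circ g_t)$, rounded to the storage
format with a further relative error of at most $2^{-B}/4$. By
Lemma~\ref{lem:ratio}, its approximation parameter is at most
\[
(2L+1)\eta_j+2^{-B}\le3\ell\,\eta_j+2^{-B}\le\eta_{j+1}.
\]
This establishes the invariant for level $j+1$.

Each of the $J$ levels takes time $\tOh(B^3\cdot\MM(n,\ell))$ and succeeds with
high probability, and $B=\tOh(b)$. This proves Theorem~\ref{thm:main}.\qed

\section{Applications}\label{sec:applications}

\subsection{NFAs with Few Runs}

\begin{proof}[Proof of Theorem~\ref{thm:nfa}]
Let $M$ have initial state $q_0$, and let $c_1,\dots,c_\ell$ be the letters of
the input. As in the reduction to node colors in~\cite{BGKL24}, we use pairs
$(q,c)$ of a state and a letter as indices. Such a pair means that $M$ is in
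state $q$ and is about to read $c$. Let $A((q',c'),(q,c))=1$ if $(q,c,q')$ is a
transition, and let it be $0$ otherwise. Let $d_t$ be the indicator vector of
the pairs with $c=c_t$, where for $t=1$ we also require $q=q_0$.

Then $x_t(q,c)$ is the number of runs from $q_0$ to $q$ on $c_1\cdots c_t$.
Every nonzero entry of $T_{s,t}$ counts the runs between two states on
$c_{s+1}\cdots c_t$, and hence lies in $[1,K]$. So the spread is at most $K$.
The dimension is $n|\Sigma|$, and one matrix product in this dimension takes
time $O(|\Sigma|^2\,\MM(n,\ell))$.

Run Theorem~\ref{thm:main} for $b=1,2,4,\dots$, each time stopping at its time
bound. After each attempt, let $\chi_t$ be the indicator vector of the support
of the $t$-th output, and let $\chi_0=\one$. With one matrix product, check that
$\supp(\chi_t)=\supp(A(d_t\circ\chi_{t-1}))$ for all $t$. If the check succeeds,
then all supports are correct by induction, and we stop. If $b$ exceeds $n$, we
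run the textbook algorithm instead.

Every attempt with $2^b\ge K$ succeeds with probability at least $15/16$, and
the time bound grows by a factor of $8$ from one attempt to the next. The
expected total time is therefore within a constant factor of the time of the
first such attempt.
\end{proof}

If an upper bound $K$ is given, then $b=O(\log(2K))$ and rounding to the nearest
integer even yield the exact number of runs to each state.

\subsection{Hidden Markov Models}

For positive matrices the spread is automatically bounded.

\begin{lemma}\label{lem:positive}
If all entries of $A$ lie in $[1,R]$ and all entries of the vectors $d_t$ lie in
$\{0,\dots,R'\}$, then the spread is at most $R^2R'$.
\end{lemma}
\begin{proof}
We have $T_{s,t}=YD_{s+1}$, where $Y=A$ or $Y=AXA$ for a nonnegative matrix $X$.
Every entry of $AXA$ lies between $\sigma$ and $R^2\sigma$, where $\sigma$ is
the sum of the entries of $X$. So in both cases the nonzero entries of $Y$
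differ by a factor of at most $R^2$. Multiplication by $D_{s+1}$ costs a further
factor of at most $R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hmm}]
(a) Let $A(v,u)=Q\,p(u,v)$ and $d_1(u)=Q^2\pi(u)\,e(u,o_1)$, and let
$d_t(u)=Q\,e(u,o_t)$ for $t\ge2$. By Lemma~\ref{lem:positive} the spread is at
most $Q^4$. We have
\[
x_t(v)=Q^{2t+1}\Pr[o_1,\dots,o_t,\ X_{t+1}=v],
\]
so the likelihood is $Q^{-2\ell-1}\sum_vx_\ell(v)$.

The backward vectors $\beta_\ell=\one$ and
$\beta_{t-1}=A^{\mathsf T}(d_t\circ\beta_t)$, for $t=\ell,\dots,2$, form another
instance of Weighted Colored Walk with spread at most $Q^4$. The posterior
distribution of $X_t$ is proportional to $x_{t-1}\circ d_t\circ\beta_t$.

To sample a hidden path, draw $X_\ell=u$ with probability proportional to
$d_\ell(u)x_{\ell-1}(u)$. Then, for $t=\ell-1,\dots,1$, draw $X_t=u$ with
probability proportional to $A(X_{t+1},u)\,d_t(u)\,x_{t-1}(u)$. This takes
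$O(n\ell)$ arithmetic operations.

If we use $\eta$-approximations of all forward and backward vectors, the
likelihood is correct within $e^{\pm\eta}$, the posteriors within
$e^{\pm4\eta}$, and the probability of each sampled path within
$e^{\pm2\eta\ell}$. So it suffices to apply Theorem~\ref{thm:main} twice with
parameter $O(\log(2Q\ell/\eps))$.

(b) Let $\gamma=1/\lceil8\ell/\eps^2\rceil$ and
$\lambda=\ell\gamma\le\eps^2/8$. Replace the transition probabilities by
\[
p'(u,v)=(1-\gamma)\,p(u,v)+\gamma/n .
\]
They are positive, and all probabilities are multiples of $\gamma/(Qn)$. Write
$\Pr'$ for probabilities in the new model. For every hidden path $X$ and every
$o$,
\[
\textstyle\Pr'[X,o]\ge(1-\lambda)\Pr[X,o].
\]
Hence $\Lambda(o)=\Pr'[o]/\Pr[o]$ is at least $1-\lambda$. Its expectation over
observations from the original model is at most $1$. By Markov's inequality
applied to $\Lambda-(1-\lambda)$, with probability at least $1-\eps$ we have
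\[
1-\lambda\le\Lambda(o)\le1+\lambda/\eps\le1+\eps/8 .
\]
For such $o$ and all $X$ it follows that
$\Pr'[X\mid o]\ge(1-\eps/4)\Pr[X\mid o]$. So the two posterior distributions
have total variation distance at most $\eps/4$. Now apply part~(a) to the new
model with accuracy $\eps/4$.
\end{proof}

\subsection{Probabilistic Automata and Viterbi Paths}

A probabilistic automaton has an initial distribution $\pi$, a stochastic
transition matrix $p_c$ for each letter $c\in\Sigma$, and a set of accepting
states.

\begin{corollary}\label{cor:pfa}
Given an $n$-state probabilistic automaton whose probabilities are multiples of
$1/Q$, and any string of length $\ell$, the acceptance probability can be
computed with additive error $\eps$, with high probability, in time
$\tOh(\log^3(2Q/\eps)\cdot|\Sigma|^2\cdot\MM(n,\ell))$.
\end{corollary}
\begin{proof}
Mix each $p_c$ with the uniform transition matrix at rate
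$\gamma=1/\lceil2\ell/\eps\rceil$. This changes the acceptance probability by at
most $\eps/2$. Use the pairs $(q,c)$ from the proof of Theorem~\ref{thm:nfa}.
Let $A((q',c'),(q,c))$ be the new probability of moving from $q$ to $q'$ on $c$.
Let $d_t$ select the $t$-th letter, and multiply $d_1$ by $\pi$. After scaling
to integers, $A$ is positive, so Lemma~\ref{lem:positive} and
Theorem~\ref{thm:main} apply.
\end{proof}

\begin{corollary}\label{cor:viterbi}
Let costs $c(u,v)\in\{1,\dots,C\}$ and $c_t(u)\in\{0,\dots,C\}$ be given for all
$u,v\in[n]$ and $t\in[\ell]$. The minimum of
$\sum_{t=1}^\ell\big(c_t(v_{t-1})+c(v_{t-1},v_t)\big)$ over all
$v_0,\dots,v_\ell$ can be approximated within a factor $1\pm\eps$, with high
probability, in time $\tOh((C/\eps)^3\cdot\MM(n,\ell))$.
\end{corollary}
\begin{proof}
Let $k=\lceil4\log(2n)/\eps\rceil$, and set $A(v,u)=2^{k(C-c(u,v))}$ and
$d_t(u)=2^{k(C-c_t(u))}$. The spread is at most $2^{3kC}$. If $\mathrm{OPT}$ is
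the minimum cost, then
\[
2^{-k\,\mathrm{OPT}}\le2^{-2kC\ell}\sum_vx_\ell(v)
\le n^{\ell+1}\,2^{-k\,\mathrm{OPT}} .
\]
A $2$-approximation of the sum thus determines $\mathrm{OPT}$ up to an additive
error of at most $((\ell+1)\log n+1)/k\le\eps\ell\le\eps\cdot\mathrm{OPT}$.
\end{proof}

\section{Relation to Known Lower Bounds}\label{sec:lower}

\subsection{Strings of Length $n$: Triangle Detection}

The first part of the next proposition is essentially the reduction of Potechin
and Shallit~\cite{PotechinS20}. We include it in order to bound the number of
runs.

\begin{proposition}
Triangle Detection in $n$-node graphs reduces in time $\tOh(n^2)$ to each of the
following problems with $O(n)$ states and $\ell=O(n)$:
\begin{enumerate}
\item NFA Acceptance with $K\le n^4$;
\item approximating the likelihood within a factor $2$ in an HMM with positive
transition probabilities and $Q=n^{O(1)}$.
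\end{enumerate}
\end{proposition}
\begin{proof}
Let the graph have node set $[n]$. Create states $s_i,a_i,b_i,t_i$ for
$i\in[n]$ over a one-letter alphabet. Add the \emph{path transitions}
$s_i\to s_{i+1}$ and $t_i\to t_{i+1}$. For each ordered pair $(i,j)$ of adjacent
nodes, add the \emph{cross transitions} $s_i\to a_j$, $a_i\to b_j$ and
$b_i\to t_j$. The initial state is $s_1$ and the accepting state is $t_n$.

An accepting run uses cross transitions $s_i\to a_j\to b_k\to t_{i'}$ and has
length $n+2+i-i'$. So the string of length $n+2$ is accepted if and only if the
graph has a triangle. A run between two given states is determined by at most
four indices, and hence $K\le n^4$.

For the second part, give each path transition probability $1-1/n$ and each
cross transition probability $1/n^2$. Send all remaining probability to a new
absorbing state. The state $t_n$ emits $1$, and all others emit $0$. The
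likelihood of $0^{n+2}1$ is zero if there is no triangle, and at least
$n^{-6}/3$ otherwise. Mixing with uniform transitions at rate $n^{-8}$ makes all
transition probabilities positive and changes the likelihood by at most
$(n+2)n^{-8}$. For large $n$, a $2$-approximation distinguishes the two cases.
\end{proof}

Hence an $O(n^{\omega-\eps})$-time algorithm for either problem, where
$0<\eps<\omega-2$, would give the same bound for Triangle Detection.

\subsection{Long Strings: Orthogonal Vectors}

The reduction from Orthogonal Vectors presented in~\cite[Section~7.1]{BGKL24}
shows the following. For every $\beta,\eps>0$, an algorithm for NFA Acceptance
with $\ell=\Theta(n^\beta)$ in time $O((n\ell)^{1-\eps})$ would refute the
Orthogonal Vectors hypothesis. In the automata of this reduction, a run between
two given states is determined by the vector gadget it enters and the position
at which it enters it. So $K=O(n\ell)$. For large $\beta$, the time
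$\tOh(\ell n^{1+\delta})$ from Theorem~\ref{thm:nfa} is therefore conditionally
optimal up to the arbitrarily small exponent $\delta$. In this regime, dense
NFAs with polynomially many runs are essentially no harder than sparse ones.

The $k$-Clique reduction of~\cite[Section~7.2]{BGKL24} also has polynomial $K$,
since a run is determined by a position and two clique gadgets.

\section{Conclusion}

For automata with few runs, and for the standard inference problems in Hidden
Markov Models, the sequential dependency between matrix-vector products is no
obstacle to fast matrix multiplication.

Our method does not cover all NFAs. In general the spread can be as large as
$n^{\Theta(\ell)}$. The threshold in Lemma~\ref{lem:gap} is then exponentially
small, and Theorem~\ref{thm:main} is slower than the textbook algorithm. The
following questions remain open.
\begin{itemize}
\item Can NFA Acceptance be solved in time $n^{o(1)}\cdot\MM(n,\ell)$ for every
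$K$?
\item Does Theorem~\ref{thm:hmm}(a) extend to models with zero transition
probabilities and worst-case observations? A positive answer would also answer
the first question.
\item Is there an analogue of Theorem~\ref{thm:main} for weights of both signs,
or over finite fields?
\item Can the algorithm be derandomized?
\end{itemize}

\end{document}
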